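\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\qs}{q_{\rm cr}}
\newcommand{\qc}{q_{\rm cav}}
\newcommand{\sgc}{\sigma_{\rm cav}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\title[Transonic Flow past Bodies of Revolution]{Vanishing Viscosity Solutions of\\ the Steady Potential Flow Equation for Transonic Flow\\ past Three-Dimensional Bodies of Revolution}
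\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with steady potential flow of a polytropic gas past a body of revolution in $\R^3$. Once the subsonic speed at infinity exceeds a critical value, supersonic regions and shocks are expected, and the existence of a flow is an open question even for a sphere. For adiabatic exponents $1<\gamma<2$ and every subsonic speed at infinity, we construct a weak solution that satisfies the slip condition, differs from the uniform stream by a field in $L^2$, and has only compressive jumps. The body need not be thin or convex, and nothing is assumed about stagnation, cavitation, or the flow angle. We first solve approximate problems, with a one-sided viscosity of relaxation type, in expanding channels from which the axis is removed. We then bound the dissipation by the total curvature of the equipotential curves, and prove strong convergence through a reduction of Young measures on the whole phase space.
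\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of steady irrotational flows of a compressible fluid past an obstacle $\mathcal O\subset\R^3$:
\begin{equation}\label{PF}
\begin{cases}
\dv\big(\vr(|\nabla\vp|)\nabla\vp\big)=0 &\text{in }\Omega=\R^3\setminus\mathcal O,\\
\vr(|\nabla\vp|)\nabla\vp\cdot\nn=0 &\text{on }\partial\mathcal O,\\
\nabla\vp\to U_\infty=(q_\infty,0,0)&\text{at infinity}.
\end{cases}
\end{equation}
Here $U=\nabla\vp$ is the velocity and $q=|U|$ the speed. For a polytropic gas with adiabatic exponent $\gamma>1$, the Bernoulli law gives, after scaling, the density and the Mach number as
\[
\vr(q)=\Big(1-\frac{q^2}{\qc^2}\Big)^{\frac1{\gamma-1}},\qquad
M^2=q^2\vr^{1-\gamma}=-\frac{q\vr'(q)}{\vr(q)},\qquad \qc^2=\frac{2}{\gamma-1}.
\]
The equation is elliptic for $q<\qs:=\sqrt{2/(\gamma+1)}$ and hyperbolic for $\qs<q<\qc$. The states $q=0$ and $q=\qc$ are called stagnation and cavitation.

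Write $X=(x,x')\in\R\times\R^2$ and $r=|x'|$. We assume that $\mathcal O$ is a compact body of revolution about the $x$-axis, whose boundary is generated by a piecewise $C^1$ simple arc that meets the axis exactly at its endpoints. For an axisymmetric potential $\vp(x,r)$, we identify $U$ with $(u,v)=(\vp_x,\vp_r)=q\,\ee$, where $\ee=(\cos\theta,\sin\theta)$. In the meridian domain $D\subset\{r>0\}$ of $\Omega$, we obtain a system of mixed type with a geometric term:
\begin{equation}\label{AX}
\dv_2(\vr U)+\frac{\vr v}{r}=0,\qquad \dv_2U^\perp=0,
\end{equation}
where $U^\perp=(-v,u)$ and $\dv_2$ is the divergence in the $(x,r)$-plane.

Subsonic solutions of \eqref{PF} were constructed by Finn-Gilbarg \cite{FG} and Dong-Ou \cite{DO}, for $q_\infty$ below a critical speed that depends on the body. The flow at the critical speed was obtained by Huang-Wang-Wang \cite{HWW}, after the planar result of Chen-Dafermos-Slemrod-Wang \cite{CDSW}; see also Wang-Wang-Wang \cite{WWW} for axisymmetric subsonic flows with vorticity. Above the critical speed one expects supersonic regions ending in shocks. The basic question is whether \eqref{PF} still has a solution in this transonic range.

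The published attempts by compensated compactness concern plane flows. Morawetz \cite{M85,M95} proved convergence of viscous approximations that are assumed to stay away from stagnation and cavitation, with bounded flow angle. A viscous model was solved by Gamba-Morawetz \cite{GM}. Chen-Slemrod-Wang \cite{CSW} designed a viscosity with invariant regions, and obtained convergence under assumptions on stagnation and on the angle. Chen-Giron-Schulz \cite{CGS} proved existence for plane flows with $\gamma=3$ that are supersonic everywhere, with cavitation allowed and with the slip condition replaced by an inequality. A conditional variational approach is due to Feistauer-Ne\v{c}as \cite{FN}. We know of no existence theorem for the three-dimensional problem \eqref{PF} above the critical speed.

We prove such a theorem for all bodies of revolution as above. The strategy is taken from the work of Chen-Perepelitsa \cite{CP} on unsteady spherically symmetric flows. One removes a shrinking neighborhood of the set where the geometric term is singular, solves a problem with a designed viscosity and an approximate constitutive law in expanding domains, and passes to the limit with estimates that are only local away from that set, using no invariant regions. In \cite{CP}, these estimates come from the mechanical energy. For \eqref{AX} no such quantity is available. We control the dissipation instead by the turning of the level curves of $\vp$, and the far field by a minimum principle built into the viscosity.

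The approximation is defined as follows. Fix speeds $q_\infty<q_0<q_1<q_2<\qs$ and put $\tau=1/\vr$. Let $\chi_0(q)$ be smooth and nonincreasing, with $\chi_0=1$ exactly on $[0,q_1]$ and $\chi_0=0$ on $[q_2,\infty)$. Define a truncated specific volume $\hat\tau(q)$, $q\ge0$, by
\[
q\hat\tau'=\chi_0M^2\hat\tau,\qquad \hat\tau(0)=1.
\]
Then $\hat\tau=\tau$ on $[0,q_1]$, $\hat\tau\le\tau$ on $[0,\qc)$, and $\hat\tau$ equals a constant $\tau_2$ on $[q_2,\infty)$. For $y\ge0$, let
\[
Z(q^2,y)=q^2-\qc^2\big(1-(\hat\tau(q)+y)^{1-\gamma}\big),
\]
which is the defect in the Bernoulli law when the density is $(\hat\tau(q)+y)^{-1}$. Let $H$ be smooth and nondecreasing, with $H(Z)=Z$ for $Z\le\qc^2$ and $H(Z)=2\qc^2$ for $Z\ge3\qc^2$. We solve
\begin{equation}\label{VS}
\begin{cases}
\dv(\rho\nabla\vp)=0,\qquad \rho^{-1}=\hat\tau(q)+y,\\[1mm]
\e\,\nabla\vp\cdot\nabla y=(\tau_2+y)\,q^2H\big(Z(\omega,y)\big),\qquad |\omega-q^2|\le\e,
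\end{cases}
\end{equation}
where $q=|\nabla\vp|$ and $\omega\ge0$ is a smoothed version of $q^2$. Retarding the density along streamlines is the device of \cite{M85,GM}. Retarding only the part $y$, which is never created at low speed, is in the spirit of the flux biasing of Osher-Hafez-Whitlow \cite{OHW}.

A \emph{channel} $\Omega'$ is the solid obtained by rotating a plane Jordan domain $D'$ bounded by the segments $\{x=\pm R,\ a\le r\le R\}$ and $\{|x|\le R,\ r=R\}$, and by a smooth arc in $\{|x|\le R,\ 0<r<R\}$ that coincides with $\{r=a\}$ near $x=\pm R$. We pose \eqref{VS} in $\Omega'$ with
\begin{equation}\label{BC}
\vp|_{x=\pm R}=\pm q_\infty R,\qquad y|_{x=-R}=0,\qquad \partial_\nn\vp=0\ \text{ on the lateral boundary}.
\end{equation}
We fix channels $\Omega_j\subset\Omega$, with $a_j\to0$ and $R_j\to\infty$, such that every compact set $\mathcal K\subset\Omega$ satisfies $\mathcal K\cap\Omega_j=\mathcal K\cap\{r>a_j\}$ for large $j$.

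An entropy pair is a vector field $\Q(q,\theta)$ with $\dv_2\Q=0$ for all smooth plane flows. Introduce the Chaplygin variable and coefficient
\[
\sigma=\int_{\qs}^q\frac{\vr(s)}{s}\,ds\in(-\infty,\sgc],\qquad K(\sigma)=\frac{1-M^2}{\vr^2}.
\]
For $k\in\mathbb C$, each solution $(A,B)(\sigma)$ of
\begin{equation}\label{ODE}
B'=kA,\qquad A'=kKB
\end{equation}
generates two entropy pairs ({\it cf.} \cite{M95,CSW}):
\begin{equation}\label{EP}
\Q^\pm=e^{\pm ik\theta}\big(\pm iA\vr U+BU^\perp\big).
\end{equation}
We write $\Q_k^\pm$ for the pairs generated by the solution $(A_k,B_k)$ with $e^{-k\sigma}(A_k,B_k)\to(1,1)$ as $\sigma\to-\infty$. For integers $k\geq 1$, they are continuous functions of $U$ on $\{|U|\le\qc\}$.

\begin{theorem}\label{main}
Let $1<\gamma<2$ and $0<q_\infty<q_0<\qs$. Then there are $\e_j\to0$ and classical solutions $(\vp_j,y_j)$ of \eqref{VS}--\eqref{BC} in $\Omega_j$ such that, along a subsequence, $\nabla\vp_j\to U$ a.e. and in $L^p_{loc}(\Omega)$ for all $p<\infty$. The limit is $U=\nabla\vp$, where $\vp$ is axisymmetric and locally Lipschitz with $|U|\le\qc$, and it solves \eqref{PF} in the following sense:
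\begin{enumerate}
\item[(i)] For every $\chi\in C_0^\infty(\R^3)$,
\[
\int_\Omega\vr(|U|)\,U\cdot\nabla\chi\,dX=0;
\]
\item[(ii)] $U-U_\infty\in L^2(\Omega)$, and $\vp-q_\infty x\to0$ as $|X|\to\infty$;
\item[(iii)] $\dv_2\Q_k^\pm(U)$ is a locally finite measure in $D$ for every integer $k\ge1$, and every jump of $U$ is compressive. That is, if $X_0\in D$ and $U(X_0+t\xi)$ converges in $L^1_{loc}(\R^2)$, as $t\to0^+$, to the function with constant values $U_+\ne U_-$ on $\{\pm\xi\cdot\nn>0\}$, then
\begin{equation}\label{EC}
(U_+-U_-)\cdot\nn<0;
\end{equation}
\item[(iv)] Let $\zeta$ be smooth near $X\in\Omega$, and axisymmetric if $X$ is on the axis. If $\vp-\zeta$ has a local minimum at $X$ and $|\nabla\zeta(X)|<q_0$, then $\dv(\vr(|\nabla\zeta|)\nabla\zeta)(X)\le0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The test functions in (i) need not vanish on the axis or on the body, so (i) contains the three-dimensional equation and the exact slip condition. By (ii), the supersonic region has finite volume. When mass crosses a jump, \eqref{EC} says that the density increases in the direction of the flow. Property (iv) is an admissibility condition that also applies on the axis.
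\end{remark}

\begin{remark}
We do not claim uniqueness or $BV$ regularity, and we do not show that the cavitation set $\{|U|=\qc\}$ is empty. The range of $\gamma$ includes the physical range $1<\gamma\le\frac53$.
\end{remark}

\section{Existence of Classical Solutions of the Approximate Potential Flow Equations}

In this section the channel $\Omega'$ is fixed, and constants may depend on $\Omega'$ and $\e$ unless we say otherwise.

\begin{theorem}\label{exist}
For every $\e>0$, problem \eqref{VS}--\eqref{BC} has an axisymmetric solution $(\vp,y,\omega)\in C^1(\overline{\Omega'})$, smooth away from the edges of $\Omega'$, with $y\ge0$ and with $\nabla\vp\ne0$ on $\overline{\Omega'}\cap\{|x|<R\}$. If $\e\le\e_0(\Omega')$, then
\begin{equation}\label{qbound}
q\le6\qc\qquad\text{for } |x|\le R-1.
\end{equation}
\end{theorem}

For given $y$, the first equation in \eqref{VS} is elliptic. The second is an ordinary differential equation along streamlines. We couple them by a fixed point argument, and then obtain \eqref{qbound} from the maximum principle.

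We will often use the nondivergence form of \eqref{VS}, which follows from $\dv U=\rho U\cdot\nabla\rho^{-1}$:
\begin{equation}\label{ND}
\Delta\vp-\mu\,\ee\cdot\nabla^2\vp\,\ee=f,\qquad
f:=\rho U\cdot\nabla y=\frac{\rho(\tau_2+y)}{\e}\,q^2H\big(Z(\omega,y)\big).
\end{equation}
Here $\mu=\rho q\hat\tau'(q)$ satisfies $0\le\mu\le M^2(q_2)<1$, and $1\le\rho(\tau_2+y)\le\tau_2$.

\subsection{Construction of the Solution}

Let $y^*=\tau_2\exp(4\qc^2q_\infty R/\e)$ and
\[
\mathcal Y=\{y\in C(\overline{D'}):0\le y\le y^*\}.
\]
For $y\in\mathcal Y$, the map $U\mapsto\rho U$ has Jacobian $\rho(I-\mu\,\ee\otimes\ee)$, so it is Lipschitz and strongly monotone. Hence $\dv_2(r\rho\nabla\vp)=0$ has a unique solution $\vp\in H^1(D')$ under the conditions on $\vp$ in \eqref{BC}. It satisfies $|\vp|\le q_\infty R$ and depends continuously on $y$.

Define $\psi$ by $\nabla\psi=r\rho U^\perp$, with $\psi=0$ on the lower side. On the upper side, $\psi$ equals $(2q_\infty R)^{-1}\int_{D'}r\rho q^2$, which lies between positive constants independent of $y\in\mathcal Y$.

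\begin{lemma}\label{homeo}
The map $\FF=(\vp,\psi)$ is injective on $\overline{D'}$. The maps $\FF$ and their inverses are equicontinuous for $y\in\mathcal Y$.
\end{lemma}

\begin{proof}
Map $D'$ conformally onto a rectangle, corners to corners. The sides of $D'$ are smooth, and near the corners they are straight and perpendicular, so this map is a smooth diffeomorphism of the closures. Across each side, reflect oddly the component of $\FF$ that is constant there, and reflect the other one evenly. Repeated reflection gives a quasiregular map of the plane with uniformly bounded distortion. It differs from an orientation-preserving affine isomorphism by a doubly periodic map, so it is proper and has degree one. Nonconstant quasiregular maps are open, discrete, and sense-preserving, hence this map is a homeomorphism. The last claim is the compactness of normalized quasiconformal maps of bounded distortion. See \cite{AIM} for these facts.
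\end{proof}

For $\eta>0$ and $\xi\in\R^2$, put
\[
\tilde\omega(\xi)=\int_{D'}q^2e^{-|\xi-\FF|^2/\eta}\,dxdr\Big/\int_{D'}e^{-|\xi-\FF|^2/\eta}\,dxdr,
\]
and solve
\[
\e\,\partial_{\xi_1}\tilde y=(\tau_2+\tilde y)H\big(Z(\tilde\omega,\tilde y)\big),\qquad \tilde y(-q_\infty R,\xi_2)=0.
\]
Since $Z(\cdot,0)\ge0$ and $H\le2\qc^2$, we have $0\le\tilde y\le y^*$ for $|\xi_1|\le q_\infty R$. The function $\tilde y$ is smooth, with local derivative bounds independent of $y\in\mathcal Y$. By Lemma \ref{homeo}, $y\mapsto\tilde y\circ\FF$ is a continuous compact map of $\mathcal Y$ into itself, so it has a fixed point.

Set $\omega=\tilde\omega\circ\FF$. Since $U\cdot\nabla\psi=0$, the fixed point satisfies \eqref{VS}--\eqref{BC}, except possibly for the bound $|\omega-q^2|\le\e$. The function $y$ is H\"older continuous because $\FF$ is. The regularity theory of uniformly elliptic equations in divergence form with H\"older coefficients \cite{GG}, applied after reflection, gives $\vp\in C^{1,\alpha}(\overline{D'})$. Then $\psi,y\in C^{1,\alpha}(\overline{D'})$, the reflected $\vp$ is in $H^2_{loc}$, and a Schauder bootstrap gives smoothness away from the corners.

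Near a point with $|x|<R$, the reflected $\vp$ solves $\Delta_2\vp+\mathbf b\cdot\nabla\vp=0$ with bounded $\mathbf b$. By the Hartman-Wintner theorem \cite{HW}, at least four branches of a level set would meet at a critical point. This contradicts Lemma \ref{homeo}, so $\nabla\vp\neq0$ there.

It remains to choose $\eta$. We use the following planar estimate ({\it cf.} \cite[Theorem 12.4]{GT}). If $\vp\in H^2(B_t)$ and $a^{il}\vp_{il}=F$, with measurable uniformly elliptic coefficients, then
\[
t\sup_{B_{t/2}}|\nabla\vp|+t^{1+\alpha}[\nabla\vp]_{\alpha,B_{t/2}}\le C\big(\osc_{B_t}\vp+t^2\sup_{B_t}|F|\big).
\]
By \eqref{ND}, it applies to the reflected $\vp$ with $|F|\le C(1+|\nabla\vp|^2)$, uniformly in $\eta$. Suppose that $L=\max|\nabla\vp|\ge1$. Center the ball at a maximum point and take $t=\delta/L$. Then $\delta\le C(\osc_{B_t}\vp+\delta^2)$. For a small fixed $\delta$, equicontinuity bounds $t$ from below.

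Thus $\vp$ is bounded in $C^{1,\alpha}(\overline{D'})$, uniformly in $\eta$. With Lemma \ref{homeo}, this shows that $\omega-q^2\to0$ uniformly as $\eta\to0$. We fix $\eta$ so that $|\omega-q^2|\le\e$.

\subsection{Maximum Principle Estimates}

We first prove \eqref{qbound}. On $\{q>3\qc\}$, equation \eqref{ND} reads $\Delta\vp=\lambda q^2$ with $\lambda=2\qc^2/\e$. There
\[
\Delta\log q=\frac{|\nabla^2\vp|^2+U\cdot\nabla\Delta\vp}{q^2}-2|\nabla\log q|^2\ge\frac{\lambda^2q^2}{6}-8|\nabla\log q|^2 .
\]
On the lateral boundary, the Neumann condition gives $|\partial_\nn\log q|\le C'$, where $C'$ bounds the curvature and $\nn$ is the outer normal.

Choose a smooth $\chi:\overline{\Omega'}\to[0,2]$, independent of $\e$, that vanishes exactly at $x=\pm R$, is at least $1$ for $|x|\le R-1$, and has $\partial_\nn\log\chi<-C'$ on the lateral boundary. The maximum of $\chi q$ is attained in the interior. If $q>3\qc$ at that point, then $\nabla\log q=-\nabla\log\chi$ and $\Delta\log q\le-\Delta\log\chi$ give $\lambda\chi q\le C(\Omega')$. For small $\e$ we get $\chi q\le6\qc$ in either case. Theorem \ref{exist} is proved.

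\medskip
The next lemma expresses the one-sided character of the viscosity. Let
\[
\LL\zeta=\Delta\zeta-\vr(|\nabla\zeta|)^{1-\gamma}\,\nabla\zeta\cdot\nabla^2\zeta\,\nabla\zeta=\frac{\dv(\vr(|\nabla\zeta|)\nabla\zeta)}{\vr(|\nabla\zeta|)} .
\]

\begin{lemma}\label{touch}
Let $\e\le q_1^2-q_0^2$. Then $f\le0$ wherever $q\le q_0$. Moreover, there is $c_0>0$, independent of $\e$ and $\Omega'$, with the following property. If $\vp-\zeta$ has an interior local minimum at a point where $|\nabla\zeta|\le q_0$ and $|\nabla^2\zeta|\le c_0/\e$, then $\LL\zeta\le0$ at that point.
\end{lemma}

\begin{proof}
If $q\le q_0$, then $\omega\le q_1^2$ and
\[
Z(\omega,y)=\qc^2\big((\tau(\sqrt\omega)+y)^{1-\gamma}-\tau(\sqrt\omega)^{1-\gamma}\big)\le-c\min\{y,1\}.
\]
Hence $f\le-cq^2\rho y/\e$. Also $\mu=(1-\rho y)M^2$. At the minimum point, $\nabla\zeta=U$ and $\nabla^2\zeta\le\nabla^2\vp$. Therefore
\[
\LL\zeta\le f-\rho yM^2\,\ee\cdot\nabla^2\zeta\,\ee\le q^2\rho y\big(C|\nabla^2\zeta|-c/\e\big).\qedhere
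\]
\end{proof}

\section{Reduction of Young Measures with Stagnation and Cavitation}

We will have no bound on the flow angle, so we compactify it. Let $\mathbb S$ be the dual of the discrete group $\mathbb Q$. It is a compact metrizable group, $\R$ injects into it, and $e^{ik\theta}$ is a continuous function on $\mathbb S$ for each $k\in\mathbb Q$. We write $\mathbf a\times\mathbf b=a_1b_2-a_2b_1$ and $\av{\cdot}=\int\cdot\,d\nu$.

\begin{theorem}\label{reduction}
Let $\nu$ be a measure on $(0,\qc]\times\mathbb S$ of mass at most one, such that
\begin{equation}\label{TR}
\av{\Q\times\PP}=\av{\Q}\times\av{\PP}
\end{equation}
for all $\Q,\PP\in\{\Q_k^\pm:k\in\mathbb Q,\ k\ge1\}$. Then $\nu$ is zero or a unit Dirac mass.
\end{theorem}

Separated entropy pairs were used for this purpose by Morawetz \cite{M95}, and the exponential pairs in the hyperbolic region go back to DiPerna \cite{DiP}. The pairs that concentrate at extreme states are singular at stagnation or grow exponentially in $\theta$, and we have no dissipation estimate for them. We therefore first extend \eqref{TR} to these pairs by analytic continuation in $k$.

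\subsection{Estimates for the Entropy Pairs}

Note that $e^\sigma$ is comparable to $q$, and that $dK/dq=-(\gamma+1)M^4/(q\vr^2)$. Thus $K$ decreases, $K(0)=0$, and $K=1+O(e^{4\sigma})$ as $\sigma\to-\infty$. On $[0,\sgc)$ put $g=\sqrt{-K}$. With primes denoting $d/d\sigma$, we have
\[
g'>0,\qquad g^2\le\frac{M^2}{\vr^2}=\Big(\frac1\vr\Big)',\qquad W(\sigma):=\int_0^\sigma g\le W(\sgc)<\infty .
\]
Let $m=\vr q^2=\vr U\times U^\perp$, and
\[
E_{kl}=m(A_kB_l+A_lB_k),\qquad O_{kl}=m(A_kB_l-A_lB_k).
\]
Then
\begin{equation}\label{cross}
\Q_k^+\times\Q_l^-=iE_{kl}e^{i(k-l)\theta},\qquad \Q_k^\pm\times\Q_l^\pm=\pm iO_{kl}e^{\pm i(k+l)\theta}.
\end{equation}

\begin{lemma}\label{ent}
{\rm (a)} For every solution of \eqref{ODE}, the functions $B$ and $\vr A$ are continuous on $[0,\sgc]$, with $\vr A=-kB$ at $\sgc$, and
\[
|B|+|\vr A|\le e^{C(1+|k|)}\big(|A(0)|+|B(0)|\big)\qquad\text{on }[0,\sgc].
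\]

{\rm (b)} The solution $(A_k,B_k)$ exists and is analytic for $\re k>-\frac34$, and
\[
|B_k|+|\vr A_k|\le e^{C(1+|k|)}q^{\re k}.
\]
For $|\re k|<\frac34$, we have $A_kB_{-k}+A_{-k}B_k=2$.

{\rm (c)} There is $C_0\ge2$ such that, if $k=t+i\kappa$ and $-e^{-C_0(1+|\kappa|)}\le t<0$, then
\[
E_{k\bar k}\ge|t|\,e^{-C_0(1+|\kappa|)}q^{2+2t}\qquad\text{for }0<q\le\qc .
\]
\end{lemma}

\begin{proof}
(a) As $g$ increases, $V=|B|+|A|/(1+g)$ satisfies $V'\le|k|(1+g)V$. This bounds $B$ and shows that $B'$ is integrable. The claims on $\vr A$ follow from $A'=-kg^2B$, because $g^2/(1/\vr)'$ is at most $1$ and tends to $1$ at $\sgc$.

(b) For $\sigma\le0$, the functions $b_+=e^{-k\sigma}A_k$ and $b_-=e^{-k\sigma}B_k$ are determined by
\[
b_\pm(\sigma)=1+\frac k2\int_{-\infty}^\sigma\big(1\pm e^{-2k(\sigma-s)}\big)(K(s)-1)\,b_-(s)\,ds .
\]
The kernel is bounded by $C|k|e^{2s}$. Iteration gives analyticity and $|b_\pm|\le e^{C|k|}$, and (a) covers $\sigma\ge0$. The Wronskian $A_kB_{-k}+A_{-k}B_k$ is constant, and tends to $2$ at $-\infty$.

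(c) We drop the index $k$. We have $E_{k\bar k}=2m\re(A\bar B)$ and
\[
\big(\re(A\bar B)\big)'=t\big(K|B|^2+|A|^2\big).
\]
For $t=0$, this gives $\re(A\bar B)=1$. In that case $\re(\overline{A(0)}B)$ solves $G''=\kappa^2g^2G$ with $G(0)=1$ and $G'(0)=0$, so $|B|\ge1/|A(0)|$ on $[0,\sgc]$.

Now use the Cauchy estimates in $k$. If $C_0$ is large, then for $t$ in the stated range,
\[
e^{-2t\sigma}\re(A\bar B)\ge\tfrac12\ \ (\sigma\le0),\qquad |B|\ge L^{-1},\quad|\vr A|\le L\ \ (\sigma\ge0),
\]
where $L=e^{C(1+|\kappa|)}$ and $C$ does not depend on $C_0$. This proves (c) for $\sigma\le0$. For $\sigma\ge0$,
\[
\big(\re(A\bar B)\big)'\ge\frac{|t|}{\vr^2}\Big(\frac{M^2-1}{L^2}-L^2\Big)\ge|t|\Big(\frac{1}{2L^2}\Big(\frac1\vr\Big)'-L^{C}\Big).
\]
The last inequality is clear where $M^2\ge4L^4$, and elsewhere $1/\vr$ is bounded by a power of $L$. Integrating from $0$, we get $\re(A\bar B)\ge|t|/(2L^2\vr)$ when $C_0$ is large.
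\end{proof}

\subsection{Boundedness of the Flow Angle}

We need a version, with an amplitude, of the L\'evy-Raikov theorem on analytic characteristic functions ({\it cf.} \cite{Luk}).

\begin{lemma}\label{moments}
Let $\Pi$ be a finite measure and $\Theta\ge0$ a measurable function. Let $\mathcal N\subset\mathbb C$ be an open rectangle centered at $0$ that contains $I=i[-\kappa_1,\kappa_1]$, where $\kappa_1\ge0$. Let $h(d,\cdot)$ be measurable, uniformly bounded, even and analytic in $d\in\mathcal N$, with $h\ge c>0$ for $d\in I$. Suppose that
\[
F(d)=\int h(d)\cos(d\Theta)\,d\Pi,
\]
defined for small real $d$, extends analytically to $\mathcal N$. Then $\int e^{\kappa\Theta}d\Pi<\infty$ for some $\kappa>\kappa_1$, and the formula for $F$ holds on $I$.
\end{lemma}

\begin{proof}
Suppose that $\Theta^{2n}$ is integrable, and let $p_n$ be the Taylor polynomial of the cosine of degree $2n$. Then $\int h(d)(\cos-p_n)(d\Theta)\,d\Pi$ is even, analytic, and $o(d^{2n})$, hence $O(d^{2n+2})$. The remainder $\cos-p_n$ has one sign, and $\re h\ge c/2$ for small $d$. By Fatou's lemma, $\Theta^{2n+2}$ is integrable. So all moments are finite.

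Let $u_n=\frac1{n!}\int\Theta^nd\Pi$ for even $n$, and $u_n=0$ for odd $n$. Comparing Taylor coefficients at $0$ and using the Cauchy estimates, we find $\delta>0$ such that
\begin{equation}\label{rec}
c\,u_n\le C\delta^{-n}+C\sum_{i=1}^n\delta^{-i}u_{n-i}.
\end{equation}
By induction, $u_n=O(L^n)$ with $L=(1+2C/c)/\delta$. Hence
\[
\kappa^*:=\sup\Big\{\kappa:\int e^{\kappa\Theta}d\Pi<\infty\Big\}>0 .
\]
Suppose that $\kappa^*\le\kappa_1$. For $0<\kappa<\kappa^*$,
\[
\int h(i\kappa)e^{\kappa\Theta}d\Pi=2F(i\kappa)-\int h(i\kappa)e^{-\kappa\Theta}d\Pi,
\]
and the right side is analytic near $\kappa^*$. Expand at a point $\kappa_0<\kappa^*$ close to $\kappa^*$. This gives \eqref{rec} for $u_n=\frac1{n!}\int\Theta^ne^{\kappa_0\Theta}d\Pi$, with $c,C,\delta$ independent of $\kappa_0$. Thus $\kappa^*\ge\kappa_0+1/L$, which is false for $\kappa_0$ near $\kappa^*$.
\end{proof}

Translating $\theta$ by an element of $\mathbb S$ multiplies each $\Q_k^\pm$ by a constant and rotates all of them by the same angle. It therefore preserves \eqref{TR}.

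\begin{lemma}\label{angle}
After a translation in $\theta$, the measure $\nu$ of Theorem {\rm\ref{reduction}} is concentrated on $(0,\qc]\times[-L,L]$ for some $L<\infty$.
\end{lemma}

\begin{proof}
The proof has three steps. Put $s=k+l$ and $d=k-l$. In integrals with respect to $\nu\otimes\nu$, a tilde marks the second variable, and $\Theta=\theta-\tilde\theta$.

\smallskip
1. Any four vectors in $\mathbb C^2$ satisfy
\begin{equation}\label{plu}
(\mathbf a_1\times\mathbf a_2)(\mathbf a_3\times\mathbf a_4)-(\mathbf a_1\times\mathbf a_3)(\mathbf a_2\times\mathbf a_4)+(\mathbf a_1\times\mathbf a_4)(\mathbf a_2\times\mathbf a_3)=0 .
\end{equation}
Apply this to the averages of $\Q_k^+,\Q_k^-,\Q_l^+,\Q_l^-$. By \eqref{TR} and \eqref{cross}, for rational $k,l\ge1$,
\begin{equation}\label{FF}
F(s,d):=\iint E_{kl}\tilde E_{kl}\cos(d\Theta)=\iint O_{kl}\tilde O_{kl}\cos(s\Theta)+\av{E_{kk}}\av{E_{ll}}.
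\end{equation}
For rational $|d|\le\frac14$, the left side is analytic and uniformly bounded for $s$ in
\[
\mathcal U=\{-1<\re s<5,\ |{\rm Im}\,s|<1\}.
\]
For rational $s\in[3,4]$, the right side is analytic and uniformly bounded for $|d|<1$.

We use the two-constants theorem: for each $s\in\mathcal U$ there is $\vartheta(s)>0$ such that an analytic function bounded by $1$ on $\mathcal U$ and by $\delta\le1$ on $[3,4]$ is bounded by $\delta^{\vartheta(s)}$ at $s$. At $s_0=-2e^{-C_0}$, it gives $|F(s_0,d)-F(s_0,0)|\le C|d|^{\vartheta(s_0)}$. Consequently, with $t=s_0/2$,
\[
\iint E_{tt}\tilde E_{tt}\,(1-\cos(d\Theta))\to0\qquad\text{as }d\to0\text{ in }\mathbb Q .
\]
The weight is positive by Lemma \ref{ent}(c). So the weighted law of $\Theta$, which is symmetric, has a Fourier transform on $\mathbb Q$ that is continuous at $0$. This transform extends to a continuous positive definite function on $\R$. By Bochner's theorem and uniqueness of Fourier transforms on $\mathbb S$, we have $\Theta\in\R$ almost everywhere. After a translation, $\nu$ is thus a measure on $(0,\qc]\times\R$. By continuity, \eqref{TR} and \eqref{FF} hold for all real $k,l\ge1$.

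\smallskip
2. We now argue as in Bernstein's theorem on separately analytic functions. The Chebyshev coefficients $c_n(s)$ of $F(s,\cdot)$ on $[-\frac14,\frac14]$ are analytic and uniformly bounded in $\mathcal U$, and $|c_n|\le C2^{-n}$ on $[3,4]$. Hence $|c_n(s_0)|\le C2^{-n\vartheta(s_0)}$, and $F(s_0,\cdot)$ is analytic near $0$.

Apply Lemma \ref{moments} to $|\Theta|$, with $s=s_0$, $\kappa_1=0$, and
\begin{equation}\label{hPi}
h=E_{kl}\tilde E_{kl}(q\tilde q)^{-2-s},\qquad \Pi=(q\tilde q)^{2+s}\,\nu\otimes\nu .
\end{equation}
It shows that $(q\tilde q)^{2+s_0}e^{\kappa|\Theta|}$ is integrable for some $\kappa>0$. Both sides of \eqref{FF} are therefore jointly analytic in a complex neighborhood of $(s_0,4)\times\{0\}$, and \eqref{FF} holds there.

\smallskip
3. Given $\kappa>0$, let $s=-2e^{-C_0(1+\kappa)}$. For this real $s$, the right side of \eqref{FF} is analytic in $|\re d|<1$ and bounded by $e^{C(1+|d|)}$. By Lemma \ref{ent}(c), Lemma \ref{moments} applies to \eqref{hPi} with $\kappa_1=2\kappa$. It gives
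\[
\iint(q\tilde q)^2\cosh(2\kappa\Theta)\le e^{C(1+\kappa)},
\]
with $C$ independent of $\kappa$. Letting $\kappa\to\infty$ shows that $\Theta$ is essentially bounded, and hence so is $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}

Assume that $\nu\ne0$. By Lemma \ref{angle} and analyticity, \eqref{TR} and \eqref{FF} hold for all parameters with real part greater than $-\frac34$. For $|k|<\frac34$, the solutions $(A_k,B_k)$ and $(-A_{-k},B_{-k})$ of \eqref{ODE} form a basis, and they generate $\Q_k^\pm$ and $\Q_{-k}^\mp$. So \eqref{TR} holds for all pairs \eqref{EP} with $|k|<\frac34$, including $\vr U$ and $U^\perp$. There are five steps.

\smallskip
1. \emph{Measures carried by cavitation.} Suppose that $\av m=0$. At $\qc$ we have $E_{kl}=-s\qc^2B_kB_l$ and $O_{kl}=-d\qc^2B_kB_l$, and $B_k\ne0$ for small $k$. For small real $d\ne0$ and $s=2d$, identity \eqref{FF} becomes
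\[
0=\iint\big(4\cos(d\Theta)-\cos(2d\Theta)-3\big)=-2\iint(1-\cos(d\Theta))^2 .
\]
Thus $\nu$ is a point mass. Its mass is one by \eqref{TR}, since $E_{kk}(\qc)\ne0$ for small $k\neq 0$. From now on, $\av m>0$.

\smallskip
2. \emph{Extension to all $k$.} Let $(-S_k,T_k)$ solve \eqref{ODE} with value $(0,1)$ at $\sigma=0$, and let $\PP_k^\pm$ be its pairs. Applying \eqref{plu} to the averages of $\PP_k^+,\PP_k^-,\vr U,U^\perp$ gives, for small $k$,
\begin{equation}\label{star}
\av m\av{mS_kT_k}=\iint m\tilde m\,S_k\tilde T_k\cos(k\Theta).
\end{equation}
For $\sigma\le0$, the functions $S_k$ and $T_k$ are power series in $k$ with nonnegative coefficients, bounded by $e^{|k||\sigma|}$. For real $k>0$, comparison with the system with constant coefficient $K=\frac9{16}$ gives $S_kT_k\ge c_kq^{-3k/2}$ for small $q$.

Let $k_0=\sup\{k:\av{mq^{-k}}<\infty\}\ge2$. The right side of \eqref{star} is analytic for $|k|<k_0$, and the contribution of $\{\sigma\ge0\}$ to the left side is entire. Hence the power series of $\int_{\sigma<0}mS_kT_k\,d\nu$ converges for $0<k<k_0$. By monotone convergence, $\frac32k_0\le k_0$, so $k_0=\infty$.

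Thus all negative powers of $q$ are integrable. Solutions of \eqref{ODE} with fixed data at $\sigma=0$ are entire in $k$. It follows that \eqref{TR} holds for all pairs \eqref{EP} with arbitrary complex parameters, and that \eqref{star} holds for all $k$.

\smallskip
3. \emph{Measures with subsonic mass.} Suppose that $\nu(\sigma<0)>0$, and let $k\to+\infty$. We omit the index $k$.

For $\sigma\ge0$, the function $T^2+S^2/g^2$ is nonincreasing and starts from $1$. So $|T|\le1$ and $|\vr S|\le k$ there. For $\sigma\le0$, both $S$ and $T$ are nonincreasing, and $-(S/T)'=k(K-(S/T)^2)$. Hence $0\le S\le T$, and $S\ge cT$ for $k\ge 1$ on each half-line $\sigma\le\sigma_1<0$. In particular, $T(\sigma_1)/T(\sigma_2)$ grows exponentially in $k$ when $\sigma_1<\sigma_2\le0$.

Identity \eqref{star} says that $\iint\mathcal H=0$, where
\[
\mathcal H=m\tilde m\big((S-\tilde S)(T-\tilde T)+(S\tilde T+\tilde ST)(1-\cos(k\Theta))\big).
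\]
We have $\mathcal H\ge0$ if $\sigma,\tilde\sigma<0$, and $|\mathcal H|\le Ck$ if $\sigma,\tilde\sigma\ge0$. If $\sigma<0\le\tilde\sigma$, then $\mathcal H\ge m\tilde mST-CkmT$.

Suppose that $m\nu$ is not concentrated on one level of $\sigma$. Then there are $\sigma_1<\sigma_2<0$ such that it charges both $\{\sigma\le\sigma_1\}$ and $\{\sigma\ge\sigma_2\}$. With $I=\int_{\sigma\le\sigma_1}mT^2d\nu\ge cT(\sigma_1)^2$, the bounds above give
\[
cI\le Ck\Big(1+\int_{\sigma<0}mT\,d\nu\Big)\le Ck\sqrt I .
\]
This contradicts the exponential growth of $T(\sigma_1)$.

So $m\nu$ is concentrated on a level $\sigma_1<0$, and
\[
\iint m\tilde m(1-\cos(k\Theta))\le Ck/T(\sigma_1)\to0 .
\]
Averaging in $k$ shows that $m\nu$ is a point mass. Hence $\nu$ is an atom of some mass $p>0$ at level $\sigma_1$, plus a measure on $\{q=\qc\}$. Relation \eqref{TR} for $\PP_k^+,\PP_k^-$ gives $(p-p^2)ST=O(k^2T)$ at $\sigma_1$. Therefore $p=1$.

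\smallskip
4. \emph{Exponential pairs.} In the remaining case, $\nu$ has compact support in $[0,\sgc]\times\R$. For $\kappa\ge1$, let $G$ solve $G''=\kappa^2g^2G$ with $G(0)=1$ and $G'(0)=0$. A second solution is $\check G=G\int_\sigma^{\sgc}G^{-2}$. Put $p=G'/(\kappa G)$ and $\check p=-\check G'/(\kappa\check G)$; both are nonnegative. Taking $k=-i\kappa$ in \eqref{EP} gives the pairs
\[
\Q_1=e^{\kappa\theta}G\,(U^\perp-p\vr U),\qquad \Q_2=e^{-\kappa\theta}\check G\,(U^\perp-\check p\vr U).
\]
The Wronskian identity $\kappa(p+\check p)G\check G=1$ implies $|\Q_1\times\Q_2|\le C$.

From $p'=\kappa(g^2-p^2)$, we see that $p\le g$, that $p$ increases with $\sigma$ and with $\kappa$, and that $p\uparrow g$ as $\kappa\to\infty$. Also $\vr p\le\kappa$, with equality at $\sgc$. By Dini's theorem, applied to $\int_0^\sigma p$ and to $\arctan(\vr p)$,
\[
\frac{\log G}{\kappa}\uparrow W,\qquad \frac{\Q_1}{|\Q_1|}\to\mathbf R:=\frac{\ee^\perp-\sqrt{M^2-1}\,\ee}{M},
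\]
uniformly on $[0,\sgc]$. With $w=\theta+W$, we obtain $e^{\kappa w-o(\kappa)}\le|\Q_1|\le C\kappa e^{\kappa w}$.

The pair $\Q_2$ vanishes at cavitation, and $|\Q_2|\le Ce^{-\kappa\theta}/G$. Since $\check G(\sigma)\ge\delta G(\sigma)G(\sigma+\delta)^{-2}$ for small $\delta>0$, we have $\kappa^{-1}\log|\Q_2|\to-w$ for $\sigma<\sgc$. Moreover $\check p\ge g$: otherwise $\check p'=\kappa(\check p^2-g^2)$ would keep $\check p$ bounded up to $\sgc$, contradicting $\check G(\sgc)=0$. As $\vr g+\vr\ge c$, it follows that
\begin{equation}\label{nonzero}
(\vr U+U^\perp)\times\Q_2=e^{-\kappa\theta}\check Gq^2(\vr\check p+\vr)\ge c|\Q_2| .
\end{equation}

Finally, $\Q_1\times\mathbf R=e^{\kappa\theta}q\vr(g-p)G/M\ge0$, which equals $\qc e^{\kappa\theta}G$ at cavitation. The equation for $G$ gives
\[
\big((g-p)G\big)(\sigma)=\int_0^\sigma g'(s)G(s)e^{-\kappa(W(\sigma)-W(s))}ds .
\]
Since $g'>0$, we conclude that
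\begin{equation}\label{gnl}
\kappa^{-1}\log(\Q_1\times\mathbf R)\to w\qquad\text{for }0<\sigma\le\sgc .
\end{equation}

\smallskip
5. \emph{Measures without subsonic mass.} Let $w_+$ be the maximum of $w$ on the support of $\nu$, and let $w_-$ be its essential infimum on $\{\sigma<\sgc\}$. Suppose that $w_-<w_+$.

By Step 4, $\av{|\Q_1|}=e^{\kappa w_++o(\kappa)}$ and $\av{|\Q_2|}=e^{-\kappa w_-+o(\kappa)}$. Along a sequence $\kappa\to\infty$, the vector measures $\Q_i\nu/\av{|\Q_i|}$ converge weakly to measures $\mathbf r_i$, with integrals $\mathbf y_i\in\R^2$. Here $\mathbf r_1=\mathbf R\pi$ for a probability measure $\pi$ on $\{w=w_+\}$, and $\mathbf r_2$ is carried by $\{w\le w_-\}$. Passing to the limit in \eqref{TR} gives
\[
\mathbf y_1\times\mathbf y_2=0,\qquad \int\PP\times d\mathbf r_i=\av\PP\times\mathbf y_i
\]
for every pair $\PP$ of the form \eqref{EP}. By \eqref{nonzero}, $\mathbf y_2\ne0$. So $\mathbf y_1$ is a multiple of $\mathbf y_2$, and
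\[
\Big|\int\PP\times\mathbf R\,d\pi\Big|\le C\sup_{\sigma\ge0,\,w\le w_-}|\PP|,
\]
with $C$ independent of $\PP$.

If $\pi(\sigma>0)>0$, take $\PP=\Q_1$. The right side is at most $C\kappa e^{\kappa w_-}$, which contradicts \eqref{gnl} and Fatou's lemma. Otherwise, $\pi$ is the unit mass at $(\sigma,\theta)=(0,w_+)$, where $\mathbf R=\ee^\perp$. Take
\[
\PP=e^{\kappa\theta}(BU^\perp-\kappa^{-1}B'\vr U),\qquad B=G\int_0^\sigma G^{-2}.
\]
The left side is $ce^{\kappa w_+}/\kappa$ and the right side is at most $C\kappa e^{\kappa w_-}$, again a contradiction.

Thus, almost everywhere on $\{\sigma<\sgc\}$, the function $W+\theta$ equals its maximum over the support. The reflection $\theta\mapsto-\theta$ preserves \eqref{TR}, so the same holds for $W-\theta$. Hence $\nu$ restricted to $\{\sigma<\sgc\}$ is a point mass, at which $W$ is maximal over the whole support. This excludes cavitation. The mass is one because $\av m=\av{\vr U}\times\av{U^\perp}$. \qed

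\section{Proof of Theorem \ref{main}}

Choose $\e_j\to0$ with $\e_j\le\min\{\e_0(\Omega_j),q_1^2-q_0^2\}$, and let $(\vp_j,y_j)$ be given by Theorem \ref{exist}. All constants below are independent of $j$. We omit the index $j$ when no confusion can arise.

\subsection{A Priori Estimates Independent of $\e$}

Define $\bar q\in[0,\qc)$ by $\vr(\bar q)=\rho$, and write $Z=Z(q^2,y)=q^2-\bar q^2$. The function $\tau-\hat\tau$ increases strictly from $0$ to $\infty$ on $[q_1,\qc)$. Let $q_e(y)$ be its inverse. The identities
\[
\tau(\bar q)=\hat\tau(q)+y,\qquad \tau(q_e)=\hat\tau(q_e)+y,
\]
together with the monotonicity of $\tau$, $\hat\tau$, and $\tau-\hat\tau$, show that
\begin{equation}\label{between}
\bar q\ \text{ lies between }\ q\ \text{ and }\ q_e(y).
\end{equation}

\begin{lemma}\label{diss}
For every compact set $\mathcal K\subset D$ and all large $j$,
\[
\int_{\mathcal K}\Big(\frac{q^2Z^2}{\e}+\e|\nabla U|^2\Big)dxdr\le C(\mathcal K).
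\]
\end{lemma}

\begin{proof}
1. Let
\[
\Lambda(q,y)=\int_{q_1}^q\frac{\hat\tau(s)}s\,ds+\int_0^y\log\frac{q}{q_e(s)}\,ds,\qquad \mathcal D=f\log\frac q{q_e(y)} .
\]
Then $\rho U\cdot\nabla\Lambda=\ee\cdot\nabla q+\mathcal D$. Since $\ee\cdot\nabla q=\dv_2U-q\dv_2\ee$ and $\dv_2(\rho U)=-\rho v/r$, we obtain
\begin{equation}\label{balance}
\mathcal D=q\dv_2\ee+\dv_2\big((\rho\Lambda-1)U\big)+\frac{\rho\Lambda v}{r}.
\end{equation}
As $q\dv_2\ee=\dv_2(\theta U^\perp)$, this is a relaxed form of the special entropy identity of \cite{OHW,CSW}. The function $\rho q\Lambda$ extends continuously to $(q,y)\in[0,6\qc]\times[0,\infty]$. By \eqref{between}, \eqref{qbound}, and $|\omega-q^2|\le\e$,
\begin{equation}\label{Dlower}
\mathcal D\ge c\,q^2Z^2/\e-C .
\end{equation}

\smallskip
2. Let $B\Subset D$ be a disc. Since $\vp$ has no critical points, almost every level set $\{\vp=h\}\cap\overline B$ consists of simple arcs that meet $\partial B$ transversally at their endpoints. Let $N(h)$ be the number of endpoints. Orient the arcs by $\ee^\perp$; their curvature is then $\dv_2\ee$.

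Close such an arc by an arc of $\partial B$. By the theorem of turning tangents \cite{Hopf}, its total signed curvature is $2\pi$ minus the two exterior angles and the angle of the circular arc. This number lies in $(-2\pi,2\pi)$, and it is a continuous function of the endpoints and the end directions alone. The coarea formula gives
\begin{equation}\label{turn}
\Big|\int_Bq\dv_2\ee\,dxdr\Big|\le\pi\int N(h)\,dh\le\pi\int_{\partial B}q\,ds\le C .
\end{equation}
Integrating \eqref{balance} over $B$ and using \eqref{Dlower}, we bound $\int_Bq^2Z^2/\e$.

\smallskip
3. For $\chi\in C_0^\infty(\Omega\cap\{r>0\})$, integration by parts gives
\[
\int\chi^2|\nabla^2\vp|^2dX\le\int\chi^2|\Delta\vp|^2dX+C\int|\chi||\nabla\chi||\nabla^2\vp|\,dX .
\]
By \eqref{ND}, $|\Delta\vp|\le M^2(q_2)|\nabla^2\vp|+|f|$, and $M(q_2)<1$. Hence $\|\chi\nabla^2\vp\|_{L^2}\le C(1+\|\chi f\|_{L^2})$. Since $|f|\le C(1+q^2|Z|/\e)$, the lemma follows from Step 2.
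\end{proof}

We next carry Lemma \ref{touch} up to the inner wall $r=a_j$.

\begin{lemma}\label{axis}
Let $\zeta$ be smooth and axisymmetric near an axisymmetric compact set $\mathcal K\subset\Omega$, with $|\nabla\zeta|<q_0$ and $\LL\zeta>0$ on $\mathcal K$. For a suitable constant $C_1$, put $\zeta_j=\zeta+C_1a_j^2\log r$. Then, for large $j$, the function $\vp_j-\zeta_j$ has no local minimum relative to $\overline{\Omega_j}$ at a point of $\mathcal K$.
\end{lemma}

\begin{proof}
Take $C_1>\sup_{\mathcal K}|\zeta_r|/r$. Then $\partial_r(\vp_j-\zeta_j)<0$ on $r=a_j$, so there is no minimum on that wall. For $r\ge a_j$, the added term is harmonic, has gradient $O(a_j)$, and has Hessian $O(a_j^2/r^2)$. Since $\partial_r\zeta_j=O(r)$, we get $\LL\zeta_j=\LL\zeta+O(a_j)>0$. Lemma \ref{touch} then excludes interior minima.
\end{proof}

\begin{lemma}\label{oscil}
Let $w_j=\vp_j-q_\infty x$. There are constants $L$ and $C_2$ such that, for every $X_0$ off the axis with $|X_0|\ge L$,
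\[
w_j(X_0)\le\min_{\overline{\Omega_j}}w_j+C_2\qquad\text{for all large }j .
\]
\end{lemma}

\begin{proof}
The proof has four steps. We show that a large value of $w_j$ would make the inflow into the channel exceed the outflow.

\smallskip
1. Let $M_\infty=M(q_\infty)$, $\LL_\infty=\Delta-M_\infty^2\partial_x^2$, and $|X|_*^2=x^2/(1-M_\infty^2)+r^2$. On functions of $t=|X|_*$, the operator $\LL_\infty$ acts as $t^{-2}\partial_tt^2\partial_t$. Fix a smooth $h$ on $(0,\infty)$ with
\[
(t^2h')'>0,\qquad h'=1\ \ (t\le1),\qquad t^2h'=2-t^{-1/2}\ \ (t\ge4),\qquad h(\infty)=0 .
\]
For a length $\ell$ chosen below, let $dY$ be the uniform probability measure on the circle obtained by rotating $X_0/\ell$ about the axis. Let $\mathcal T$ be the open $|\cdot|_*$-neighborhood of this circle of radius $1$. Put
\[
\Gamma=h(|X|_*)+\Gamma_0,\qquad \Gamma_0(X)=\int\big(3|X-Y|_*^{-1}+|X-Y|_*^{-3/2}\big)dY .
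\]
On $\{|X|_*\ge1\}\setminus\mathcal T$, the function $\LL_\infty\Gamma$ is comparable to $|X|_*^{-7/2}+\int|X-Y|_*^{-7/2}dY$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Gam}
|\nabla\Gamma|^2+|\nabla^2\Gamma|^2\le C\LL_\infty\Gamma\le C
\end{equation}
on this set, uniformly in $X_0$ and $\ell$. Also $|X|_*\Gamma\to1$ at infinity.

\smallskip
2. Let $\mathcal O\subset\{|X|_*<t_0\}$, and let $\delta>0$ be small. For a large $\ell=\ell(\delta)$, there is an axisymmetric cutoff $0\le\eta\le1$, equal to $1$ for $|X|_*\le2t_0$ and to $0$ for $|X|_*\ge\ell$, with $|X||\nabla\eta|+|X|^2|\nabla^2\eta|\le\delta^2$. Choose $L$ so large that, for $|X_0|\geq L$, the ball $\{|X|_*\le1\}$ is disjoint from $\overline{\mathcal T}$ and $|\nabla\Gamma_0|+|\nabla^2\Gamma_0|\le\delta$ on it. Set
\[
\zeta=q_\infty x(1-\eta)+\delta\ell\,\Gamma(X/\ell).
\]
On $\{|X|_*\ge t_0\}\setminus\ell\mathcal T$, we have $|\nabla\zeta|\le q_\infty+C\delta<q_0$ and $|\zeta-q_\infty x|\le C\ell$. We also have $\LL\zeta>0$ there. For $|X|_*\ge\ell$, this follows from \eqref{Gam} and
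\[
\ell\LL\zeta\ge\delta\LL_\infty\Gamma-C\delta^2|\nabla\Gamma||\nabla^2\Gamma| .
\]
For $t_0\le|X|_*\le\ell$, the convex term $\delta|X|_*$ contributes at least $c\delta/|X|$ to $\LL\zeta$, while the other terms contribute $O(\delta^2/|X|)$. We now fix $\delta$, $\ell$, and $L$.

\smallskip
3. By construction, there is $c_1$ with
\[
\max_{|X|_*=t_0}\zeta<c_1<\min_{|X|_*=2t_0}\zeta .
\]
Since $|X|_*\Gamma\to1$, there are $t_2>t_1>\ell$ and $c_2\in(0,1)$, depending on $X_0$, such that $\ell\overline{\mathcal T}\subset\{|X|_*<t_1\}$ and
\[
\max_{|X|_*=t_2}(\zeta-q_\infty x)<c_2<\min_{|X|_*=t_1}(\zeta-q_\infty x).
\]
Let $\zeta_j$ be given by Lemma \ref{axis} on $\{t_0\le|X|_*\le t_2\}\setminus\ell\mathcal T$. For large $j$, the function
\[
\Phi=\begin{cases}
c_1-c_2,&|X|_*\le t_0,\\
\max\{\zeta_j,c_1\}-c_2,&t_0\le|X|_*\le2t_0,\\
\zeta_j-c_2,&2t_0\le|X|_*\le t_1,\\
\max\{\zeta_j-c_2,\,q_\infty x\},&t_1\le|X|_*\le t_2,\\
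q_\infty x,&|X|_*\ge t_2
\end{cases}
\]
is continuous on $\overline{\Omega_j}\setminus\ell\mathcal T$. It satisfies $|\Phi-q_\infty x|\le C_3$, with $C_3$ independent of $X_0$.

Suppose that $w_j(X_0)>\min w_j+C_2$, where $C_2=2C_3+C\ell$. By symmetry and \eqref{qbound}, $w_j>\min w_j+2C_3$ on $\ell\overline{\mathcal T}\cap\overline{\Omega_j}$. So the set $\mathcal M$ of minimum points of $\vp_j-\Phi$ does not meet $\ell\overline{\mathcal T}$.

By Lemma \ref{axis}, the branch $\zeta_j-c_2$ is not active at any point of $\mathcal M$. The constant branch is not active either, because $\nabla\vp_j$ is nonzero and tangent to the lateral boundary. Hence $\vp_j-\Phi=w_j$ near $\mathcal M$.

At a point of $\mathcal M$ with $|x|<R_j$, we have $\nabla w_j=0$. So $f\le0$ nearby, and $w_j$ is a supersolution of the linear operator in \eqref{ND}. By the strong maximum principle and the Hopf lemma, $\mathcal M$ is relatively open in the connected set $\overline{\Omega_j}\cap\{|x|<R_j\}$. It is also closed, and it is not the whole set. Therefore $\mathcal M\subset\{x=\pm R_j\}$. Thus $w_j$, which vanishes on the two ends, is positive next to them.

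\smallskip
4. On $x=R_j$, Step 3 gives $0\le\partial_x\vp_j\le q_\infty$, so that
\[
\rho\,\partial_x\vp_j\le\vr(q_\infty)q_\infty .
\]
On $x=-R_j$, it gives $\partial_x\vp_j\ge q_\infty$. Equality away from the edges is excluded by the Hopf lemma, since $f\le0$ near such a point. As $y=0$ there and $q/\hat\tau(q)$ is strictly increasing, $\rho\,\partial_x\vp_j>\vr(q_\infty)q_\infty$. The two ends have the same area, so this contradicts $\dv(\rho\nabla\vp_j)=0$.
\end{proof}

\subsection{Entropy Dissipation Estimates}

Since $U_j\ne0$ in the simply connected meridian domain of $\Omega_j$, it has a smooth real angle $\theta_j$.

\begin{proposition}\label{Hminus}
For every $k\ge1$, there are vector fields $\mathbf V_j$ such that, on compact subsets of $D$, $\mathbf V_j$ is bounded in $L^\infty$, $\dv_2\mathbf V_j$ is bounded in $L^1$, and
\[
\mathbf V_j-\Q_k^+(\min\{q_j,\qc\},\theta_j)\to0\qquad\text{in }L^2 .
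\]
The same holds for $\Q_k^-$, by complex conjugation.
\end{proposition}

\begin{proof}
1. Put $\beta=B_ke^{ik\theta}$ and $\lambda=i(A_k+kB_k/\vr)e^{ik\theta}$, regarded as functions of $(q,\theta)$. Then $\Q_k^+=\lambda\vr U+\beta U^\perp-\beta_\theta U$. By \eqref{ODE},
\begin{equation}\label{NP}
\vr\lambda_\theta=N:=\beta_{\theta\theta}-q\beta_q,\qquad \vr\lambda_q=P:=\frac{(q\beta)_{q\theta}}{q}.
\end{equation}
Since $k\ge1$, Lemma \ref{ent} gives $|N|\le Cq$ and $|P|\le C$. Since $\gamma<2$, we get
\[
|\lambda|\le C\Big(1+\int_0^q\frac{ds}{\vr(s)}\Big)\le C\vr^{\gamma-2}.
\]
Therefore $q(\vr A_k)_q=kB_k-\vr M^2(A_k+kB_k/\vr)$ is bounded. As $q(B_k)_q=k\vr A_k$, the function $B_k$ is $C^{1,1}$ in $q$ up to $\qc$. Extend $B_k$ affinely and $C^1$ to $q>\qc$, and define $N$ and $P$ there by the expressions in $\beta$ in \eqref{NP}. They are Lipschitz on $[q_1/2,6\qc]\times\R$.

\smallskip
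2. Let a dot denote $U\cdot\nabla$. For any Lipschitz function $\tilde\lambda$, put $\mathbf V=\tilde\lambda\rho U+\beta U^\perp-\beta_\theta U$. The equations $\dv_2U^\perp=0$ and $\dv_2(\rho U)=-\rho v/r$ give
\[
\dv_2\mathbf V=\mathcal E[\tilde\lambda]-\frac{\rho\tilde\lambda v}r,\qquad
\mathcal E[\tilde\lambda]:=\rho\,U\cdot\nabla\tilde\lambda-N\dot\theta-P\dot q .
\]
Note that $|\dot\theta|\le|\nabla U|$, $|\dot q|\le q|\nabla U|$, and, locally, $|\dot\rho/\rho|=|\Delta\vp|\le C(1+|\nabla U|)$.

For $q\le q_1$, use $\lambda^0=\lambda(q,\theta)$. By \eqref{NP},
\[
|\mathcal E[\lambda^0]|=\Big|\frac{\rho}{\vr(q)}-1\Big|\,|N\dot\theta+P\dot q|\le Cq|Z||\nabla U| .
\]
For $q\ge q_1/2$, we have $\bar q\ge q_1/2$ by \eqref{between}, and we use
\[
\lambda^1=\lambda(\bar q,\theta)+\frac{q-\bar q}{\rho}P(q,\theta).
\]
With bars denoting values at $(\bar q,\theta)$,
\[
\mathcal E[\lambda^1]=(\bar N-N)\dot\theta+(\bar P-P)\dot{\bar q}+(q-\bar q)\big(\dot P-P\dot\rho/\rho\big).
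\]
Since $|\dot{\bar q}|\le C|\dot\rho/\rho|$, this is bounded by $C|Z|(1+|\nabla U|)$. For $q_1/2\le q\le q_1$, we have $\bar q\ge q$, and \eqref{NP} gives $\rho|\lambda^1-\lambda^0|\le C|Z|$.

\smallskip
3. Let $\tilde\lambda$ interpolate between $\lambda^0$ and $\lambda^1$ through a smooth cutoff in $q\in[q_1/2,q_1]$. Then $\rho\tilde\lambda$ is bounded, and
\[
|\dv_2\mathbf V|\le C(1+q|Z||\nabla U|),\qquad |\mathbf V-\Q_k^+(\min\{q,\qc\},\theta)|\le Cq|Z| .
\]
For the second bound, use $\vr\lambda=N/(ik)$. The proposition follows from Lemma \ref{diss}.
\end{proof}

\subsection{Strong Convergence and the Entropy Condition}

We recall the div-curl lemma of Murat and Tartar \cite{Mur,Tar} in the form we need. If two sequences of plane vector fields are bounded in $L^\infty_{loc}$, converge weakly, and have divergences bounded in $L^1_{loc}$, then their cross products converge weakly to the cross product of the limits. Indeed, the divergences are compact in $H^{-1}_{loc}$ by interpolation.

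Pass to a subsequence along which $(\min\{q_j,\qc\},\theta_j)$ generates a Young measure on $[0,\qc]\times\mathbb S$. The pairs $\Q_k^\pm$ with rational $k\ge1$ are continuous on this space and vanish at $q=0$. By Proposition \ref{Hminus}, the restriction of the Young measure to $\{q>0\}$ satisfies \eqref{TR} at almost every point of $D$. By Theorem \ref{reduction}, the Young measure is a Dirac mass or is carried by $\{q=0\}$. Also $(q_j-\qc)_+\to0$ in $L^2_{loc}(D)$ by Lemma \ref{diss}. With \eqref{qbound}, we obtain along a further subsequence
\begin{equation}\label{conv}
U_j\to U,\qquad \rho_jU_j\to\vr(|U|)U\qquad\text{a.e. and in }L^p_{loc}(\Omega),\quad p<\infty,
\end{equation}
where $|U|\le\qc$.

By \eqref{qbound} and Lemma \ref{oscil}, we may assume that $\vp_j-\min w_j$, extended into $\{r<a_j\}$ independently of $r$, converges locally uniformly in $\Omega$. The limit $\vp$ is axisymmetric, $\nabla\vp=U$, and $w:=\vp-q_\infty x$ satisfies
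\begin{equation}\label{wbound}
w\ge0\ \text{ in }\Omega,\qquad w\le C_2\ \text{ for }|X|\ge L .
\end{equation}

The first assertion in (iii) follows from Proposition \ref{Hminus}. To prove (iv), suppose that $\LL\zeta(X)>0$, and subtract $|\cdot-X|^4$ from $\zeta$ to make the minimum strict. If $X$ is off the axis, then $\vp_j-\zeta$ has a local minimum near $X$, contrary to Lemma \ref{touch}. If $X$ is on the axis, then $\vp_j-\zeta_j$ has one, contrary to Lemma \ref{axis}.

We now prove \eqref{EC}, in three steps.

\smallskip
1. Let $\hat U$ be the function with values $U_\pm$. If $t_j\to0$ slowly enough, then $\hat U_j=U_j(X_0+t_j\,\cdot)\to\hat U$ and $(q_jZ_j)(X_0+t_j\,\cdot)\to0$ in $L^1_{loc}(\R^2)$. The rescaled potentials $\hat\vp_j$, normalized to vanish at $0$, converge locally uniformly to a piecewise linear function $\hat\vp$. The conservation laws show that
\[
z=U_\pm^\perp\cdot\nn\qquad\text{and}\qquad J=\vr(|U_\pm|)U_\pm\cdot\nn
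\]
do not depend on the sign. Along a subsequence, both $L^1$ convergences also hold on the boundary of a disc $B$ centered at $0$, of some radius $s\in(1,2)$.

Where $Z=0$, we have $\Lambda=\Lambda_0(q):=\int_{q_1}^q\tau(t)t^{-1}dt$, and $\vr q\Lambda_0$ vanishes in the limits $q\to0$ and $q\to\qc$. Rescale \eqref{balance} and use $\mathcal D\ge-C$. This gives
\begin{equation}\label{jump1}
\liminf_{j\to\infty}\int_B\hat q_j\dv_2\hat\ee_j+2s\big[(\vr\Lambda_0-1)U\cdot\nn\big]\ge0,
\end{equation}
where $[\,\cdot\,]$ is the value at $U_+$ minus the value at $U_-$.

\smallskip
2. Let $N_j(h)$ and $N(h)$ count the points of $\partial B$ where $\hat\vp_j=h$ and $\hat\vp=h$, respectively. The convergence on $\partial B$ gives $\int N_j\,dh\to\int N\,dh$, and uniform convergence gives $\liminf N_j\ge N$ almost everywhere. So $N_j\to N$ in $L^1(\R)$. By the coarea formula on $\partial B$,
\[
\int\sum_{\partial B\cap\{\hat\vp_j=h\}}|\hat U_j-\hat U|\,dh\le C\int_{\partial B}|\hat U_j-\hat U|\to0 .
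\]
Hence, along a subsequence and for almost every $h$, the endpoints and end directions of the level arcs of $\hat\vp_j$ converge to those of $\hat\vp$. By uniform convergence, the arcs join corresponding endpoints.

By Step 2 of the proof of Lemma \ref{diss}, the total curvatures of these arcs converge to those of the limiting broken lines. Their sum is bounded by $\pi N_j$. The integral in \eqref{jump1} therefore tends to $2sz[\theta]$. Here $\theta$ is continued along the segment from $U_-$ to $U_+$, and the product is zero if $z=0$.

\smallskip
3. Parametrize that segment by $u_n=U\cdot\nn$. Along it, $z\,d\theta-du_n=-u_n^2q^{-2}du_n$ and $d\Lambda_0=u_n\vr^{-1}q^{-2}du_n$. So \eqref{jump1} becomes
\[
\int_{U_-\cdot\nn}^{U_+\cdot\nn}\frac{(\vr u_n-J)\,u_n}{\vr q^2}\,du_n\le0 .
\]
The integrand is positive almost everywhere between the endpoints. This is clear if $J=0$. If $J\ne0$, it holds because $\vr u_n$ is odd in $u_n$ and, for $u_n>0$, first increases and then decreases. Hence $U_+\cdot\nn<U_-\cdot\nn$.

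\subsection{Limit in the Equation and the Far-Field Condition}

For $\chi\in C_0^\infty(\R^3)$ and large $j$, we have $\int_{\Omega_j}\rho_jU_j\cdot\nabla\chi\,dX=0$. The bound \eqref{qbound} holds up to the inner wall, so \eqref{conv} and dominated convergence give (i).

It remains to prove (ii). We use the inf-convolution technique from the theory of viscosity solutions \cite{CIL}, with a kernel of subsonic slope. Let $\mathbf A(U)=\vr(|U|)U$. Its Jacobian is symmetric and uniformly positive definite for $|U|\le q_0$.

\smallskip
1. For $0\le\delta\le1$, put
\[
\vp^\delta(X)=\inf_{Y\in\Omega}\Big(\vp(Y)+q_0\sqrt{\delta^2+|X-Y|^2}\Big).
\]
By \eqref{wbound} and $q_0>q_\infty$, there is $L_1$ such that, for $|X|>L_1$, the infimum is attained at a point with $|X-Y|\le C$, and $\vp^\delta-q_\infty x$ is bounded. We claim that
\begin{equation}\label{super}
\dv\mathbf A(\nabla\vp^\delta)\le0\qquad\text{in }\mathcal D'(\{|X|>L_1\}).
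\end{equation}

Let $\delta>0$. Then $\vp^\delta$ is semiconcave, so it has a second order Taylor polynomial $\zeta$ at almost every $X$ off the axis. We have $|\nabla\zeta(X)|<q_0$. If $Y$ is a minimizer, then $\zeta(\cdot+X-Y)$, plus a constant, touches $\vp$ from below at $Y$, up to an error $o(|\cdot-Y|^2)$.

The point $Y$ is not on the axis. Otherwise, $\nabla\zeta(X)$ would have a nonzero component orthogonal to the axis. With $x$ measured from $Y$ and $p=\zeta_x(X)$, symmetry would then give
\[
\vp\ge\vp(Y)+px+cr-C(x^2+r^2)\qquad\text{near }Y .
\]
So $px-Cx^2+nr^2$ would touch $\vp-\vp(Y)$ from below for every $n$, contradicting (iv) for large $n$.

Thus (iv) applies at $Y$ and gives $\LL\zeta(X)\le0$. Now mollify $\vp^\delta$. The corresponding divergences are bounded above, by semiconcavity, and converge almost everywhere. Fatou's lemma gives \eqref{super} for $\delta>0$.

The measures in \eqref{super} have locally bounded mass, and $\vp^\delta\to\vp^0$ uniformly. Test the difference of two of them with $\chi(\vp^\delta-\vp^{\delta'})$, where $\chi$ is a cutoff. By monotonicity of $\mathbf A$, $\nabla\vp^\delta$ converges in $L^2_{loc}$. So \eqref{super} also holds for $\delta=0$.

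\smallskip
2. Let $\tilde w=\vp^0-q_\infty x$ and $\mathcal B=\{|X|>L_1:\vp^0<\vp\}$. Almost everywhere in $\{|X|>L_1\}$, we have $\nabla\vp^0=U$ outside $\mathcal B$, and $|\nabla\vp^0|=q_0$ on $\mathcal B$. Hence
\begin{equation}\label{bad}
\mathbf 1_{\mathcal B}+|U-U_\infty|^2\le C|\nabla\tilde w|^2 .
\end{equation}
By \eqref{super}, $-\dv(\mathbf a\nabla\tilde w)=\mathfrak m$ is a nonnegative measure, where $\mathbf a=\int_0^1\nabla\mathbf A(U_\infty+t\nabla\tilde w)\,dt$ is uniformly elliptic. Testing with $\chi^2(\sup\tilde w-\tilde w)$ gives
\[
\int_{t<|X|<2t}|\nabla\tilde w|^2dX\le Ct\qquad\text{for large }t .
\]
Let $\chi_t$ be a cutoff equal to $1$ on $\{2L_1\le|X|\le t\}$ and supported in $\{L_1<|X|<2t\}$, with $|\nabla\chi_t|\le C/|X|$. By (i) and \eqref{bad},
\[
\int\chi_t\,d\mathfrak m=\int\big(\mathbf A(\nabla\vp^0)-\mathbf A(U)\big)\cdot\nabla\chi_t\,dX\le C+\frac Ct\,\big|\mathcal B\cap\{t<|X|<2t\}\big|\le C .
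\]
So $\mathfrak m$ is finite on $\{|X|\ge2L_1\}$.

\smallskip
3. Extend $\mathbf a$ to $\R^3$ by the identity matrix. Let $\chi\ge0$ be smooth, zero for $|X|\le2L_1$, and one for $|X|\ge3L_1$. Then
\[
-\dv\big(\mathbf a\nabla(\chi\tilde w)\big)=\chi\mathfrak m+f_0+\dv\mathbf f,
\]
where $f_0$ and $\mathbf f$ are bounded and compactly supported. The equation with right side $f_0+\dv\mathbf f$ has a bounded continuous solution with gradient in $L^2(\R^3)$. Subtracting it, we obtain a bounded continuous $V$ with $-\dv(\mathbf a\nabla V)=\chi\mathfrak m$.

Let $V_t$ solve the homogeneous equation in $\{|X|<t\}$ with boundary values $V$. Then
\[
c\int_{|X|<t}|\nabla(V-V_t)|^2dX\le\int_{|X|<t}(V-V_t)\chi\,d\mathfrak m\le C .
\]
Along a sequence $t\to\infty$, $V_t$ converges to a bounded entire solution, which is constant by the De Giorgi-Moser Liouville theorem \cite[Chapter 8]{GT}. Hence $\nabla V\in L^2(\R^3)$, and \eqref{bad} gives $U-U_\infty\in L^2(\Omega)$.

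By the Sobolev inequality, $w$ differs from a constant by a function in $L^6(\{|X|>L_1\})$. Being Lipschitz there, $w$ tends to that constant at infinity. Subtracting the constant from $\vp$ gives (ii). Theorem \ref{main} is proved. \qed

\end{document}
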